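\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ph}{\varphi}
\newcommand{\lt}{\rightsquigarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
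\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Anabelian geometry of Zariski germs of arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- We show that the Zariski germ of a normal arithmetic scheme of dimension at least two at a point, or along a closed subscheme of an affine open, is functorially determined by its \'etale fundamental group. The result is absolute and requires neither smoothness nor good reduction. A single invertible prime number suffices.
\end{quotation}

\section{Introduction}

\subsection{Anabelian geometry over the integers}
In his letter to Faltings \cite{Gr}, Grothendieck proposed that sufficiently small schemes of arithmetic origin can be recovered from their fundamental groups. The smallest such schemes are the generic points, and for them the answer is the theorem of Neukirch and Uchida \cite[12.2.1]{NSW} and of Pop \cite{Po1}, \cite{Po2}.

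\begin{theorem}[Neukirch--Uchida, Pop]\label{NUP}
Let $K$ and $L$ be finitely generated extension fields of\/ $\Q$. Every isomorphism $G_K\to G_L$ of absolute Galois groups is induced by a unique field isomorphism $\bar L\to\bar K$.
\end{theorem}

For smooth varieties over such fields there is also an answer at the other points: Schmidt and Stix \cite[Cor.~1.7]{SS} proved that each point has a basis of anabelian neighbourhoods. These are towers of families of hyperbolic curves.

Much less is known in mixed characteristic. For rings of $S$-integers, the analogues of Theorem~\ref{NUP} due to Ivanov \cite{Iv} and Shimizu \cite{Sh1}, \cite{Sh2} assume that $S$ has positive density. Shimizu and Yamaguchi \cite{SY} treat smooth families of hyperbolic curves. They prove the relative isomorphism conjecture, over a fixed normal base, when one prime is invertible. Over rings of $S$-integers they prove the semi-absolute version, in which the geometric subgroup is part of the data, when the invertible primes have upper density one, and they leave the case of small density open.

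We consider the local question for schemes over $\Z$ in any dimension: is the germ of an arithmetic scheme at a point, or along a closed subscheme, determined by its fundamental group alone?

\subsection{Main results}
We fix a prime number $\ell$ and work with the following class of rings.

\begin{definition}
An \textbf{arithmetic Zariski ring} over $\Z[1/\ell]$ is a noetherian normal domain in which $\ell$ is invertible, whose Jacobson radical is non-zero, and whose field of fractions is finitely generated and transcendental over $\Q$.
\end{definition}

\begin{theorem}\label{main}
Let $A$ and $B$ be arithmetic Zariski rings over $\Z[1/\ell]$. Then the natural map
\[
\Isom_{\rm Schemes}(\Spec A,\Spec B)\longrightarrow\Isom^{\rm out}\big(\pi_1(\Spec A),\pi_1(\Spec B)\big)
\]
is bijective.
\end{theorem}

The right hand side is the set of all isomorphisms of profinite groups up to conjugation. No compatibility with a Galois group is imposed. We prove the theorem in the more precise form of Theorem~\ref{main-precise}.

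Choosing $\ell$ different from two given residue characteristics, we obtain the extension of Theorem~\ref{NUP} from function fields to local rings.

\begin{corollary}\label{cor:local}
Let $X$ and $Y$ be connected normal schemes of dimension at least two, flat and of finite type over $\Z$, and let $x\in X$ and $y\in Y$ be non-generic points. Then every outer isomorphism
\[
\pi_1(\Spec\cO_{X,x})\xrightarrow{\ \sim\ }\pi_1(\Spec\cO_{Y,y})
\]
comes from an isomorphism between open neighbourhoods of $x$ and $y$ which sends $x$ to $y$. This isomorphism is unique up to shrinking the neighbourhoods.
\end{corollary}

The points may be closed, singular, or contained in multiple fibres. Next let $X$ be affine and let $Z\subset X$ be closed, with ideal $I$. The \textbf{germ} $X_{(Z)}=\Spec\,(1+I)^{-1}\cO(X)$ is the limit of the open neighbourhoods of $Z$.

\begin{corollary}\label{cor:germ}
For $i=1,2$, let $X_i$ be a connected normal affine scheme of dimension at least two, flat and of finite type over $\Z[1/\ell]$, and let $\varnothing\ne Z_i\subsetneq X_i$ be closed. Then the isomorphisms between the germs $X_{1,(Z_1)}$ and $X_{2,(Z_2)}$ correspond bijectively to the outer isomorphisms between their fundamental groups.
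\end{corollary}

\begin{remarks}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item There is no density hypothesis. For example, Corollary~\ref{cor:germ} applies to the germ of $\mathbb A^n_{\Z[1/2]}$, $n\ge1$, along the zero section, on which $2$ is the only invertible prime.
\item The condition on the radical cannot be omitted, since $\pi_1(\mathbb A^n_{\Z[1/\ell]})$ does not depend on $n$. Nor can normality be omitted, since the normalization of a cusp is a universal homeomorphism.
\item Our results concern germs. We do not prove that a closed point has an anabelian neighbourhood of finite type over $\Z$. We also make no claim about subrings of number fields, rings of positive characteristic, or rings in which no prime is invertible.
\end{enumerate}
\end{remarks}

\subsection{On homomorphisms}
Let $X$ be a connected normal noetherian $\Z[1/\ell]$-scheme whose function field $K$ is finitely generated over $\Q$. The group $\pi_1(X)$ comes with a projection to $G=\pi_1(\Spec\Z[1/\ell])$. Its \textbf{geometric subgroup} $N_X$ is the image of $G_{K\Qb}$. If these two structures are given, we can also treat homomorphisms.

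\begin{theorem}\label{hom}
Let $X$ be as above and let $B$ be an arithmetic Zariski ring over $\Z[1/\ell]$. Then the natural map
\[
\Hom^{\rm dom}(X,\Spec B)\longrightarrow\Hom^{\rm out}\big(\pi_1(X),\pi_1(\Spec B)\big)
\]
on dominant morphisms is injective. Its image consists of the homomorphisms which commute with the projections to $G$ up to conjugation and map $N_X$ onto an open subgroup of $N_{\Spec B}$.
\end{theorem}

\subsection{Outline}
Section~\ref{sec:basic} contains preliminaries. In particular, we show that the geometric subgroup is preserved by every isomorphism.

In section~\ref{sec:relative} we prove Theorem~\ref{hom}. As in \cite[\S4]{SS}, we obtain coordinate functions one at a time by applying Mochizuki's theorem \cite{Mo1} to maps to hyperbolic curves. An element of the Jacobson radical differs from every $\ell$-power root of unity by a unit, so it defines maps to punctured lines with good reduction outside $\ell$. Kummer theory then shows that the resulting coordinates satisfy the correct relations.

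It remains to recover the projection to $G$. Rather than study $G$ itself, we use divisors at infinity, whose decomposition groups see the full absolute Galois group of the residue field, so that Theorem~\ref{NUP} applies to them. In section~\ref{sec:valuations} we show that an isomorphism respects one such decomposition group up to finite index. The usual tool for this, the theory of rigid elements \cite{AEJ}, needs a character of the multiplicative group of a field, whereas our groups only provide characters of the units. The main step is Proposition~\ref{prop:valuation}, which bridges this gap. Section~\ref{sec:absolute} completes the proof of Theorem~\ref{main}.

\subsection*{Notation and conventions}
Homomorphisms of profinite groups are continuous. The words \emph{algebraic} and \emph{transcendental}, and the symbol $\trdeg$, refer to the base field $\Q$. A \textbf{divisorial valuation} of a finitely generated field $K/\Q$ is a non-trivial valuation, trivial on $\Q$, whose residue field has transcendence degree $\trdeg K-1$. It is discrete, and its residue field is finitely generated.

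We let $M\subset\Qb$ be the maximal extension of $\Q$ unramified outside $\ell$ and $\infty$, so that $G=\Gal(M/\Q)$, and we let $R$ be the integral closure of $\Z[1/\ell]$ in $M$. The group $R^\times$ is $\ell$-divisible. We write $\mu$ for the group of $\ell$-power roots of unity and put $\mu_0=\mu\cup\{0\}$. The difference of two distinct elements of $\mu_0$ lies in $R^\times$.

For $X$ as in Theorem~\ref{hom} we choose an algebraic closure $\bar K\supset\Qb$ and let $\tilde K\subset\bar K$ be the maximal extension of $K$ which is \'etale over $X$. It contains $M$. We write $\Pi_X=\Gal(\tilde K/K)=\pi_1(X)$ and $\pr:\Pi_X\to G$ for the projection, which has open image. A change of the embedding $\Qb\subset\bar K$ changes $\pr$ by an arbitrary inner automorphism of $G$. For a ring $B$ we abbreviate $\Pi_{\Spec B}$ and $N_{\Spec B}$ to $\Pi_B$ and $N_B$.

\section{Basic properties of Zariski rings}\label{sec:basic}

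Throughout, $B$ is an arithmetic Zariski ring over $\Z[1/\ell]$ with Jacobson radical $J$ and field of fractions $L$.

\subsection{The universal covering}
Let $\tilde B$ be the integral closure of $B$ in $\tilde L$. It contains $R$, and its Jacobson radical $\tilde J$ contains $J$. Every monic polynomial over $\tilde B$ with invertible discriminant splits into linear factors. In particular, $\tilde B^\times$ is $\ell$-divisible. The ideal $J$ contains a transcendental element: if $0\ne j\in J$ and $b\in B$ is transcendental, then $j$ or $jb$ is one. A connected finite \'etale covering of $\Spec B$ is again the spectrum of an arithmetic Zariski ring.

By a valuation of a ring we mean a pair $(\fp,w)$, where $\fp$ is a prime ideal and $w$ is a Krull valuation of its residue field $k(\fp)$, taken up to equivalence.

\begin{definition}
A valuation $(\fp,w)$ of a ring is \textbf{remote} if for every $x\in k(\fp)^\times$ there is an element $j$ of the Jacobson radical with $w(jx)<0$.
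\end{definition}

An extension of a remote valuation to an integral ring extension is remote, because the old value group is cofinal in the new one. If $v$ is a discrete valuation of $L$ with $v(b)<0$ for some $b\in B$, then $(0,v)$ is remote, as the elements $jb^n$ show.

\begin{lemma}\label{lem:residue}
The residue field of a remote valuation $(\fp,w)$ of $\tilde B$ is algebraically closed.
\end{lemma}

\begin{proof}
Let $x=a/b\in k(\fp)^\times$ with $a,b\in\tilde B$. For $j\in\tilde J$, the element $aj/(1+bj)$ lies in $\tilde J$, and
\begin{equation}\label{eq:approx}
x-\frac{aj}{1+bj}=\frac{x}{1+bj}.
\end{equation}
We can choose $j$ with $w(bj)<\min(0,w(x))$. Hence every element of $k(\fp)$ differs from the image of an element of $\tilde J$ by an element of positive value.

Let $P$ be a monic polynomial of degree $n$ over the valuation ring of $w$, and let $c_1,\dots,c_n\in\mu_0$ be distinct. By the above, there is a monic $P_1\in\tilde B[T]$ of degree $n$ which is congruent to $\prod(T-c_i)$ modulo $\tilde J$ and has the same reduction at $w$ as $P$. The discriminant of $P_1$ is a unit, so $P_1$ splits. Therefore the reduction of $P$ splits.
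\end{proof}

\subsection{The geometric subgroup}
We compare ranks of abelianizations, a device used over local fields in \cite[Lemma~1.1.4]{Mo2}.

\begin{proposition}\label{prop:geometric}
Let $X$ and $Y$ be connected normal noetherian $\Z[1/\ell]$-schemes whose function fields are finitely generated over $\Q$. Then every isomorphism $\alpha:\Pi_X\to\Pi_Y$ maps $N_X$ onto $N_Y$.
\end{proposition}

\begin{proof}
We first recall that every $\Z_\ell$-extension of a finitely generated field $K/\Q$ is constant. Let $W$ be a smooth projective model of $K$ over its field of constants. The decomposition group of a prime divisor of $W$ acts on the inertia group by the cyclotomic character, whose $\ell$-adic component has infinite image. So a character $G_K\to\Z_\ell$ is trivial on inertia, and by purity it factors through $\pi_1(W)^{\rm ab}$. The geometric part of this group is finite by \cite[Thm.~1]{KL}.

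For an open subgroup $V$ of $\Pi_X$ or $\Pi_Y$, let $k_V$ be the field of constants of its fixed field and let $\rho(V)$ be the rank of $\Hom(V,\Z_\ell)$. Since $\Z_\ell$-extensions of number fields are unramified outside $\ell$, the number $\rho(V)$ is the number of independent $\Z_\ell$-extensions of $k_V$. Class field theory gives
\[
r_2(k_V)+1\le\rho(V)\le[k_V:\Q].
\]
Let $V\supset N_X$ be open and normal in $\Pi_X$, with $k_V$ totally imaginary, and put $U=V\cdot\alpha^{-1}(N_Y)$. Then $k_{\alpha(U)}=k_{\alpha(V)}$, hence $\rho(U)=\rho(V)$. If $U\ne V$, then $[k_V:k_U]=[U:V]\ge2$ and
\[
\rho(U)\le[k_U:\Q]\le\tfrac12[k_V:\Q]<\rho(V),
\]
which is absurd. Thus $\alpha^{-1}(N_Y)\subset V$. The intersection of all such $V$ is $N_X$, because $\mu\subset\tilde K$. So $\alpha^{-1}(N_Y)\subset N_X$, and the other inclusion follows by symmetry.
\end{proof}

\subsection{Punctured lines}\label{sec:lines}
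Let $S\subset\mu_0$ be finite with $|S|\ge2$. Put $F=\Q(S)$ and
\[
C=\Spec\cO_F\big[1/\ell,\ T,\ (T-s)^{-1}\ (s\in S)\big].
\]
This is the complement of an \'etale divisor in the projective line over $\cO_F[1/\ell]$. Let $\Delta$ be the maximal pro-$\ell$ quotient of $\pi_1(C_{\Qb})$, and let $\Pi_C^{(\ell)}$ and $\Pi_{C_F}^{(\ell)}$ be the geometrically pro-$\ell$ fundamental groups. By \cite[Prop.~2.3]{St}, the sequence
\[
1\to\Delta\to\Pi_C^{(\ell)}\to\Gal(M/F)\to1
\]
is exact. As in \cite[\S1.1]{SY}, we deduce
\begin{equation}\label{eq:fibre}
\Pi^{(\ell)}_{C_F}=\Pi_C^{(\ell)}\times_{\Gal(M/F)}G_F .
\end{equation}
The Kummer classes of the units $T-s$ are defined on $\Pi^{(\ell)}_C$ and identify $\Delta^{\rm ab}$ with $\Z_\ell(1)^S$. The inertia groups at $s\in S$ map to the coordinate axis indexed by $s$, and those at $\infty$ map to the diagonal.

An element $b\in\tilde B$ with $b-s\in\tilde B^\times$ for all $s\in S$ is a point of $C$ with values in a finite \'etale $B$-algebra. It induces a homomorphism
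\[
\rho_b:\Gal\big(\tilde L/L(b,S)\big)\longrightarrow\Pi_C^{(\ell)}
\]
over $\Gal(M/F)$. If $b$ is transcendental, $\rho_b$ maps the geometric subgroup onto an open subgroup of~$\Delta$.

\section{The relative theorem}\label{sec:relative}

In this section we prove the following refinement of Theorem~\ref{hom}, whose notation we keep.

\begin{theorem}\label{hom-precise}
Let $\ph:\Pi_X\to\Pi_B$ be a homomorphism with $\pr\circ\,\ph=\pr$ which maps $N_X$ onto an open subgroup of $N_B$. Then there is a unique field embedding $\theta:\tilde L\to\tilde K$ with
\[
\theta\circ\ph(g)=g\circ\theta\qquad\text{for all } g\in\Pi_X.
\]
Moreover, $\theta(B)\subset\cO(X)$.
\end{theorem}

\subsection{Kummer classes}
We also write $\ph$ for the composite $G_K\to\Pi_X\to\Pi_B$. A unit $u\in\tilde B^\times$ has a Kummer class in $\varinjlim_V H^1(V,\Z_\ell(1))$, where $V$ runs through the open subgroups of $\Pi_B$. Likewise, $y\in\bar K^\times$ has a class in the corresponding limit for $G_K$. We write
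\[
u\lt y
\]
if $\ph$ pulls back the class of $u$ to the class of $y$. We write $y\approx y'$ if $y/y'$ is a root of unity of order prime to $\ell$. The multiplicative group of a finitely generated field is the product of a finite group and a free abelian group. Together with $\pr\circ\,\ph=\pr$, this gives the following rules.
\begin{enumerate}[label=(K\arabic*)]
\item The relation $\lt$ respects products and quotients. If $u\lt y$, then $u\lt y'$ if and only if $y\approx y'$.
\item We have $c\lt c$ for $c\in R^\times$.
\item If $u\lt y$ and $g\in G_K$, then $\ph(g)u\lt gy$.
\end{enumerate}

We use Mochizuki's theorem in the following form.

\begin{theorem}[{\cite[Thm.~A]{Mo1}}]\label{mochizuki}
Let $k$ be a number field, $K'/k$ a finitely generated regular extension, and $Y$ a hyperbolic curve over $k$. Every open homomorphism $G_{K'}\to\Pi_Y^{(\ell)}$ over $G_k$ is, up to conjugation by the geometric subgroup, induced by a dominant $k$-morphism $\Spec K'\to Y$.
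\end{theorem}

\begin{lemma}\label{lem:coordinate}
Let $b\in\tilde B$ be transcendental. Let $S\subset\mu_0$ be a possibly infinite set with $|S|\ge2$ such that $b-s\in\tilde B^\times$ for all $s\in S$. Then there is a unique transcendental $t\in\bar K$ with
\[
b-s\lt t-s\qquad\text{for all } s\in S.
\]
If $g\in G_K$ acts trivially on $\mu$ and $\ph(g)b=b$, then $gt=t$.
\end{lemma}

\begin{proof}
Suppose that $t$ and $t'$ satisfy the condition for two elements $s_1\ne s_2$. Then $t'-s_i=\varepsilon_i(t-s_i)$ with roots of unity $\varepsilon_i$. Since $t$ is transcendental, $\varepsilon_1=\varepsilon_2$. Then $(\varepsilon_1-1)(s_1-s_2)=0$, so $t'=t$. This proves uniqueness and, by (K3), the last assertion. It also reduces existence to finite $S$.

We use the notation of section~\ref{sec:lines}. Let $K'/K$ be a finite extension such that $\ph(G_{K'})$ fixes $L(b,S)$. Then $F\subset K'$. By \eqref{eq:fibre}, the homomorphisms $\rho_b\ph$ and $G_{K'}\to G_F$ combine to a homomorphism $G_{K'}\to\Pi^{(\ell)}_{C_F}$ over $G_F$. It maps $G_{K'\Qb}$ onto an open subgroup of $\Delta$, so it is open. By Theorem~\ref{mochizuki}, applied over the field of constants of $K'$, it is conjugate to the homomorphism induced by a transcendental point $t\in C(K')$. Now pull back the Kummer classes of the $T-s$.
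\end{proof}

\begin{lemma}\label{lem:difference}
Let $b,b'\in\tilde B$ both satisfy the assumptions of Lemma~\ref{lem:coordinate} for the same infinite set $S$, and let $t,t'$ be the associated elements. If $b-b'$ is a unit, then $b-b'\lt t-t'$.
\end{lemma}

\begin{proof}
For $c\in S$ put $x_c=(b-c)/(b'-c)$. Both $x_c$ and $x_c-1=(b-b')/(b'-c)$ are units. At most one $x_c$ is algebraic, since otherwise $b'$ would be algebraic, and we discard that $c$. Lemma~\ref{lem:coordinate} for the set $\{0,1\}$ gives $y_c$ with $x_c\lt y_c$ and $x_c-1\lt y_c-1$. By (K1), we have $y_c=\varepsilon_c(t-c)/(t'-c)$ with $\varepsilon_c\approx1$, and
\[
b-b'\ \lt\ z_c:=(y_c-1)(t'-c)=\varepsilon_c(t-c)-(t'-c).
\]
In particular, $z_c\approx z_{c'}$ for all $c,c'$. Let $K'/K$ be a finite extension such that $\ph(G_{K'})$ fixes $b$ and $b'$. All $\varepsilon_c$ and $z_c$ lie in $K'(\mu)$, and this field contains only finitely many roots of unity of order prime to $\ell$. So there are $c\ne c'$ with $\varepsilon_c=\varepsilon_{c'}$ and $z_c=z_{c'}$. This means $(\varepsilon_c-1)(c-c')=0$. Hence $\varepsilon_c=1$ and $z_c=t-t'$.
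\end{proof}

\subsection{Addition and multiplication}
Let $\tilde J^{\rm tr}$ be the set of transcendental elements of $\tilde J$. For $j\in\tilde J^{\rm tr}$ and $a\in\mu_0$, let $t_a(j)$ be the element which Lemma~\ref{lem:coordinate} attaches to $a+j$ and $S=\mu_0\smallsetminus\{a\}$. We put $t(j)=t_0(j)$.

\begin{proposition}\label{prop:ring}
The map $t$ extends to an injective map $t:\tilde J\to\bar K$ which is additive and multiplicative.
\end{proposition}

\begin{proof}
For $a\ne b$ in $\mu_0$ and $j,j'\in\tilde J^{\rm tr}$, Lemma~\ref{lem:difference} gives
\begin{equation}\label{eq:diff}
(a-b)+(j-j')\ \lt\ t_a(j)-t_b(j').
\end{equation}
We first take $j'=j$. By (K2), $t_a(j)-t_b(j)=\varepsilon_{ab}(a-b)$ with $\varepsilon_{ab}\approx1$. As in the previous proof, the $\varepsilon_{ab}$ lie in a finite set. For distinct $a,b\in\mu$ we obtain
\[
(\varepsilon_{a0}-\varepsilon_{ab})\,a=(\varepsilon_{b0}-\varepsilon_{ab})\,b .
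\]
So $\varepsilon_{a0}=\varepsilon_{b0}$ unless $a/b$ lies in a certain finite set. Since $\mu$ is infinite, $\varepsilon_{a0}$ is a root of unity $\varepsilon(j)$ independent of $a$, and $t_a(j)=t(j)+\varepsilon(j)a$ for all $a\in\mu_0$.

Next let $j=j'+j''$, with all three elements in $\tilde J^{\rm tr}$. By definition, $a-b+j''\lt t_a(j'')-b$. Comparing with \eqref{eq:diff}, we find roots of unity $\eta_{ab}$ with
\[
t(j)-t(j')+\varepsilon(j)a-\varepsilon(j')b=\eta_{ab}\big(t(j'')+\varepsilon(j'')a-b\big).
\]
As $t(j'')$ is transcendental, $\eta_{ab}$ is independent of $(a,b)$. Varying $b$ and then $a$ shows that $\eta_{ab}=\varepsilon(j')$ and
\[
t(j'+j'')=t(j')+\varepsilon(j')\,t(j'').
\]
By induction, $t(nj)=(1+\varepsilon(j)+\dots+\varepsilon(j)^{n-1})\,t(j)$ for all $j\in\tilde J^{\rm tr}$ and $n\ge1$. The left hand side is never zero, so $\varepsilon(j)=1$. We have shown that $t$ is additive on triples in $\tilde J^{\rm tr}$ and that
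\begin{equation}\label{eq:oneplus}
1+j\lt 1+t(j)\qquad\text{for } j\in\tilde J^{\rm tr}.
\end{equation}

The algebraic elements of $\tilde J$ form a subgroup of infinite index. For any $j\in\tilde J$ we put $t(j)=t(j+j')-t(j')$, where $j'$ is chosen with $j',j+j'\in\tilde J^{\rm tr}$. Two choices of $j'$ with transcendental difference give the same result, and any two choices can be compared with a third one in this way. We obtain an additive extension of $t$ to $\tilde J$.

Let $j,j'\in\tilde J^{\rm tr}$. The element $(1+nj)(1+j')-1=j'+n(j+jj')$ is transcendental for all but at most one $n\ge1$. For these $n$, \eqref{eq:oneplus} gives
\[
(1+nt(j))(1+t(j'))=\eta_n\big(1+t(j')+n\,(t(j)+t(jj'))\big),
\]
where the $\eta_n$ are roots of unity in a fixed finitely generated field. Some value $\eta$ occurs twice, and then the equation holds with $\eta$ identically in $n$. The constant terms give $\eta=1$, and the linear terms give $t(jj')=t(j)t(j')$. Since $\tilde J^{\rm tr}$ generates $\tilde J$ additively, $t$ is multiplicative.

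Finally, let $0\ne j\in\tilde J$ and $j'\in\tilde J^{\rm tr}$. One of $jj'$ and $jj'^2$ is transcendental and so has non-zero image. Hence $t(j)\ne0$.
\end{proof}

\subsection{Existence, uniqueness and integrality}

\begin{proof}[Proof of Theorem~\ref{hom-precise}]
Every element of $\tilde L$ is a quotient of two elements of $\tilde J$. By Proposition~\ref{prop:ring}, the rule $\theta(j/j')=t(j)/t(j')$ defines a field embedding $\tilde L\to\bar K$. By (K3) and the uniqueness in Lemma~\ref{lem:coordinate}, we have $\theta\circ\ph(g)=g\circ\theta$ for $g\in G_K$. Since $\ph$ factors through $\Pi_X$, the image of $\theta$ lies in $\tilde K$.

Let $\theta'$ be a second equivariant embedding. It acts on $\mu$ by an exponent $e\in\Z_\ell^\times$. For a unit $u$, the Kummer class of $\theta'(u)$ is therefore $e$ times the pull-back of the class of $u$. Let $j\in\tilde J^{\rm tr}$, $y=\theta(j)$ and $y'=\theta'(j)$. By \eqref{eq:oneplus}, for every $n\ge1$ the divisors of $1+ny$ and $1+ny'$ on a fixed normal projective model of $K(y,y')$ over $\Q$ have the same support. As $n$ varies, the zeros of the $1+ny$ provide infinitely many prime divisors, and only finitely many of these are poles of $y'$. The function $y-y'$ vanishes along all the others. Hence $y=y'$, and $\theta=\theta'$.

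Let $v$ be the valuation of $K$ at a point of codimension one of $X$. For $u\in B^\times$, the element $\theta(u)\in K$ has all $\ell$-power roots in $\tilde K$, which is unramified at $v$. So $v(\theta u)=0$. If $v(\theta b)<0$ for some $b\in B$, then this fails for $u=1+jb^n$ with $0\ne j\in J$ and $n$ large. Since $X$ is normal and noetherian, we conclude that $\theta(B)\subset\cO(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hom}]
A dominant morphism makes $K$ a finitely generated extension of $L$, so the induced homomorphism has the two stated properties. Conversely, let $\ph$ have these properties. After changing the embedding $\Qb\subset\bar K$, Theorem~\ref{hom-precise} applies, and $\theta|_B$ defines a dominant morphism inducing $\ph$. Any dominant morphism inducing the class of $\ph$ extends to a $\ph$-equivariant embedding $\tilde L\to\tilde K$. So injectivity follows from the uniqueness of $\theta$.
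\end{proof}

\section{Valuations at infinity}\label{sec:valuations}

\subsection{The weight argument}\label{sec:weights}
Let $Z\subset N_B$ be a closed subgroup isomorphic to $\Z_\ell$ whose normalizer in $\Pi_B$ has open image in $G$. Put $B'=\tilde B^Z$. This ring contains $R$, and its Jacobson radical is $J'=\tilde J\cap B'$. Kummer theory defines a homomorphism
\[
\sigma:B'^\times\longrightarrow\Hom(Z,\Z_\ell(1))\cong\Z_\ell .
\]
It vanishes on the $\ell$-divisible group $R^\times$. The proof of the next lemma is Nakamura's characterization of inertia by weights \cite{Na}.

\begin{lemma}\label{lem:weights}
Let $b\in B'$, and let $S\subset\mu_0$ be finite with $|S|\ge2$ and $b-s\in B'^\times$ for all $s\in S$. Then the vector $(\sigma(b-s))_{s\in S}$ is constant or has at most one non-zero entry.
\end{lemma}

\begin{proof}
We use the notation of section~\ref{sec:lines} and put $\bar Z=\rho_b(Z)\subset\Delta$. The vector generates the image of $\bar Z$ in $\Delta^{\rm ab}=\Z_\ell(1)^S$, and we may assume that it is non-zero. Then $\bar Z$ injects into $\Delta^{\rm ab}$, so its normalizer in $\Pi^{(\ell)}_{C_F}$ acts on it by the cyclotomic character. By \eqref{eq:fibre}, this normalizer has open image in $G_F$.

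Let $U\supset\bar Z$ be open in $\Delta$. The quotient of $U^{\rm ab}$ by inertia is the Tate module of the Jacobian of the corresponding complete curve. By Weil's theorem, no open subgroup of a Galois group of definition acts on a non-zero submodule of it by the cyclotomic character. Hence $\bar Z$ has trivial image in this Tate module.

Choose a homomorphism $\psi$ from $\Delta$ to a finite abelian group which is non-trivial on $\bar Z$. By the above, every $U\supset\bar Z$ contains an inertia element on which $\psi$ is non-trivial. The inertia elements form a compact subset of $\Delta$, so $\bar Z=\bigcap U$ contains such an element as well. Thus a non-zero multiple of our vector lies on a coordinate axis or on the diagonal.
\end{proof}

Applying the lemma to $b=x/y$ and $S=\{0,1\}$, we obtain:
\begin{equation}\tag{F}\label{F}
\text{if $x$, $y$, $x-y\in B'^\times$, then two of $\sigma(x)$, $\sigma(y)$, $\sigma(x-y)$ are equal.}
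\end{equation}
Suppose in addition that $\sigma(u)\ne0$ for some $u\in1+J'$. By the lemma, either $\sigma(u-c)=\sigma(u)$ for all $c\in\mu\smallsetminus\{1\}$, or $\sigma(u-c)=0$ for all these $c$. Put $\gamma=u$ in the first case and $\gamma=u^{-1}$ in the second. Then
\begin{equation}\tag{P}\label{P}
\gamma\in1+J',\qquad\lambda:=\sigma(\gamma)\ne0,\qquad\sigma(\gamma-c)=\lambda\ \text{ for all } c\in\mu\smallsetminus\{1\}.
\end{equation}

\subsection{From units to valuations}
For a field, condition \eqref{F} is the rigidity condition of Arason, Elman and Jacob; compare also the flag functions of Bogomolov and Tschinkel \cite{BT}. We need the following theorem, see \cite[Thm.~2.16]{AEJ} or \cite[Thm.~2.2.7]{EP}.

\begin{theorem}\label{AEJ}
Let $E$ be a field and let $H\subset E^\times$ be a subgroup with $-1\in H$ such that $1+x\in H\cup xH$ for all $x\in E^\times\smallsetminus H$. Then there are a subgroup $H'\supset H$ with $[H':H]\le2$ and a valuation of $E$ whose units lie in $H'$.
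\end{theorem}

Condition \eqref{P} says that $\gamma$ behaves like a function with a pole. We use it to extend $\sigma$ to non-units $f$, by approximating $\gamma^nf$ by the unit $1+\gamma^nf$.

\begin{proposition}\label{prop:valuation}
Assume \eqref{F} and \eqref{P}. Then there is a valuation $(\fp,w)$ of $B'$ such that
\begin{enumerate}[label=\rm(\alph*)]
\item $(\fp,w)$ is remote,
\item $w(\gamma)$ is not divisible by all powers of $\ell$ in the value group,
\item $(\fp,w)$ is preserved by every automorphism of $B'$ which fixes $\gamma$ and $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
All elements to which we apply $\sigma$ below are congruent modulo $J'$ to elements of $R^\times$, so they are units.

\smallskip\noindent
\emph{Step 1: We have $\sigma(\gamma^k-c)=k\lambda$ for $k\ge\ell$ and $c\in\mu\smallsetminus\{1\}$.}
For $k=\ell$, factor $\gamma^\ell-c$ into linear factors. Assume the claim for $k$, and choose $c'\in\mu\smallsetminus\{1,c\}$. For either ordering $(x,y)$ of $\gamma$ and $\gamma^k$ we have
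\[
\gamma^{k+1}-c=x(y-c')+c'(x-c/c').
\]
By \eqref{F}, $\sigma(\gamma^{k+1}-c)$ lies in $\{(k+1)\lambda,\sigma(x)\}$ for both choices of $x$. So it equals $(k+1)\lambda$.

\smallskip\noindent
\emph{Step 2: Let $f\in J'$. Either $\sigma(c+\gamma^nf)=0$ for all $n\in\Z$ and $c\in\mu$, or there is $s(f)\in\Z_\ell$ with}
\[
\sigma(c+\gamma^nf)=n\lambda+s(f)\qquad\text{\emph{for all large $n$ and all $c\in\mu$.}}
\]
Put $\beta(n,c)=\sigma(c+\gamma^nf)-n\lambda$. For $c'\ne c$ and $k\ge\ell$, apply \eqref{F} and Step~1 to
\[
\gamma^k(c+\gamma^nf)-(c'+\gamma^{n+k}f)=c\,(\gamma^k-c'/c).
\]
This gives the implication
\begin{equation}\label{eq:succ}
\beta(n,c)\ne-n\lambda\ \Longrightarrow\ \beta(n',c')\in\{\beta(n,c),-n\lambda\}\quad\text{for all } n'\ge n+\ell,\ c'\ne c.
\end{equation}
Suppose that the premise holds for one pair $(n_0,c_0)$. By \eqref{eq:succ}, it then also holds for some pair $(n,c)$ with $c\ne c_0$. Applying \eqref{eq:succ} to both pairs, we find $n_1$ such that $\beta$ takes only finitely many values on the pairs with $n\ge n_1$. We enlarge $n_1$ so that none of these values is of the form $-n\lambda$ with $n\ge n_1$. Now \eqref{eq:succ} says that $\beta(n',c')=\beta(n,c)$ whenever $n\ge n_1$, $n'\ge n+\ell$ and $c'\ne c$. Hence $\beta$ is constant for $n\ge n_1$.

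In the first case of Step~2 we put $s(f)=\infty$. Let $P$ be the set of $f\in J'$ with $s(f)\ne\infty$, and let $P^c=J'\smallsetminus P$. Both sets are stable under multiplication by $\mu$ and by $\gamma^{\pm1}$, and $s(\gamma f)=s(f)+\lambda$ on $P$. We have $\gamma-1\in P$.

We fix $\zeta\in\mu$ of order $\ell^3$. The elements
\[
e=1-\zeta,\qquad\zeta+\zeta^{-1}=\frac{1-\zeta^4}{\zeta(1-\zeta^2)},\qquad
\zeta+\zeta^{-1}-1=\frac{(1-\zeta^6)(1-\zeta)}{\zeta(1-\zeta^3)(1-\zeta^2)}
\]
lie in $R^\times$.

\smallskip\noindent
\emph{Step 3: $P^c$ is a $\Z[\mu]$-module.}
Since $-1$ is a sum of elements of $\mu$, it suffices to show that $P^c$ is closed under addition. Suppose that $f,g\in P^c$ and $h=f+g\in P$. Put
\[
x_n=(\zeta+\gamma^nf)+\gamma^\ell(\zeta^{-1}+\gamma^{n-\ell}g),\qquad y_n=\gamma^{2\ell}(1+\gamma^{n-2\ell}h).
\]
Then $\sigma(x_n)\in\{0,\ell\lambda\}$ by \eqref{F}, and $\sigma(y_n)=n\lambda+s(h)$ for large $n$. Moreover,
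\[
y_n-x_n=(\gamma^{2\ell}-\zeta)-\zeta^{-1}\gamma^\ell=\gamma^\ell(\gamma^\ell-\zeta^{-1})-\zeta .
\]
So $\sigma(y_n-x_n)$ lies in both $\{2\ell\lambda,\ell\lambda\}$ and $\{2\ell\lambda,0\}$, and it equals $2\ell\lambda$. For large $n$ the three values are distinct, which contradicts \eqref{F}.

\smallskip\noindent
\emph{Step 4: Differences.}
We apply \eqref{F}, for large $n$, to
\[
(1+\gamma^nf)-(\zeta+\gamma^ng)=e\,\big(1+\gamma^n(f-g)/e\big).
\]
For all $f,g\in J'$ we find that
\begin{equation}\label{eq:flag}
\text{two of $s(f)$, $s(g)$, $s((f-g)/e)$ are equal.}
\end{equation}
We deduce:
\begin{equation}\label{eq:generic}
\text{if $f\in P$ or $g\in P$, then $(f-\gamma^kg)/e\in P$ for all but at most one $k\in\Z$.}
\end{equation}
Indeed, if only one of $f,g$ lies in $P$, this follows from Step~3. If both do, it follows from \eqref{eq:flag} as soon as $s(f)\ne s(g)+k\lambda$.

\smallskip\noindent
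\emph{Step 5: If $f,g\in P$, then $fg\in P$ and $s(fg)=s(f)+s(g)$.}
We may multiply $g$ by a power of $\gamma$. So by \eqref{eq:generic} we may assume that $h=(f+g)/e\in P$. Consider
\[
(1+\gamma^nf)(1+\gamma^ng)-(\zeta+\gamma^{2n}fg)=e\,(1+\gamma^nh).
\]
For large $n$, the value of $\sigma$ on the first term is $2n\lambda+s(f)+s(g)$. On the second term it is $0$ or $2n\lambda+s(fg)$. On the right hand side it is $n\lambda+s(h)$, which differs from both. By \eqref{F}, the first two values agree.

\smallskip\noindent
\emph{Step 6: Extension to a field.}
By Step~3, the set $\fa=\{f\in J'\mid B'f\subset P^c\}$ is an ideal. Since $\sigma$ vanishes on $1+\fa$, the value $s(f)$ depends only on $f$ modulo $\fa$.

For $f_1,\dots,f_r\in J'\smallsetminus\fa$ there is $b\in B'$ with $bf_i\in P$ for all $i$. Indeed, if $b$ works for $f_1,\dots,f_{r-1}$ and $b'$ works for $f_r$, then by \eqref{eq:generic} the element $(b-\gamma^kb')/e$ works for all $f_i$, for almost all $k$. By Step~5, it follows that $J'\smallsetminus\fa$ is closed under multiplication. Therefore
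\[
\fp=\{x\in B'\mid(\gamma-1)x\in\fa\}
\]
is a prime ideal with $\fp\cap J'=\fa$. It also follows that any finitely many elements of $k(\fp)^\times$ can be written as $f_i/f$ with $f_i,f\in P$. By Step~5, the rule $s(f/g)=s(f)-s(g)$ defines a homomorphism
\[
s:k(\fp)^\times\longrightarrow\Z_\ell .
\]
It vanishes on the image of $R^\times$, in particular on $e$ and $-1$. So \eqref{eq:flag} shows that two of $s(x)$, $s(y)$, $s(x-y)$ are equal whenever $x\ne y$ in $k(\fp)^\times$.

We have $s=\sigma$ on $1+J'$. To see this for $u\in1+J'$, choose $f\in P$ with $uf\in P$. The difference
\[
u(1+\gamma^nf)-(\zeta+\gamma^nuf)=u-\zeta
\]
is independent of $n$, so \eqref{F} gives $\sigma(u)+s(f)=s(uf)$.

\smallskip\noindent
\emph{Step 7: The valuation.}
Theorem~\ref{AEJ} applies to $H=\ker s$, and $H'=H$ because $\Z_\ell$ is torsion-free. So $s$ factors through the value group of a valuation $w$ of $k(\fp)$. After coarsening $w$, we may assume that $s$ vanishes on no non-zero convex subgroup. Assertion (b) holds because $s(\gamma)=\lambda\ne0$.

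If $s(y)\ne0$, then $w(y)\ne0$, and $w(y)>0$ if and only if $s(1+y)=0$. Let $x=g/f\in k(\fp)^\times$ with $f,g\in P$. For large $n$ we have $s(1+\gamma^ng)=s(\gamma^ng)\ne0$. Hence $w(\gamma^nf\cdot x)<0$, which proves~(a).

Finally, we claim that $w(x)>0$ if and only if some positive power of $x$ is a product $y_1y_2$ with $s(y_i)\ne0=s(1+y_i)$. The condition is clearly sufficient. Conversely, if $w(x)>0$, the convex subgroup generated by $w(x)$ contains a value $w(y_1)>0$ with $s(y_1)\ne0$, and we can take $y_2=x^n/y_1$ with $n$ large. Thus $w$ is determined by $s$. Since $\fp$ and $s$ are determined by $\gamma$ and $\sigma$, assertion (c) follows.
\end{proof}

\subsection{Preservation of a decomposition group}
For a valuation $w$ of $\tilde B$, we write $D_w\subset\Pi_B$ for its stabilizer and $I_w\subset D_w$ for the subgroup acting trivially on its residue field. We use two standard facts.
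\begin{enumerate}[label=(G\arabic*)]
\item The absolute Galois group of a Hilbertian field has no non-trivial closed normal prosolvable subgroup \cite[Prop.~16.11.6]{FJ}. This applies to finitely generated extensions of $\Q$.
\item A field of characteristic $p$ has $\cd_p\le1$. A field of transcendence degree $n$ over $\Q$ has $\cd_p\le n+2$ for odd $p$, and if it is finitely generated, it has $\cd_p\ge n+2$ for all $p$ \cite[II, \S2 and \S4]{Se}.
\end{enumerate}

\begin{proposition}\label{prop:decomposition}
Let $A$ and $B$ be arithmetic Zariski rings over $\Z[1/\ell]$ with fields of fractions $K$ and $L$, and assume that $\trdeg K\ge\trdeg L$. Let $\alpha:\Pi_A\to\Pi_B$ be an isomorphism. Then there are valuations $v$ of $\tilde K$ and $w$ of $\tilde L$ such that
\begin{enumerate}[label=\rm(\alph*)]
\item $v$ and $w$ extend divisorial valuations of $K$ and $L$ and have algebraically closed residue fields,
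\item $\alpha^{-1}(D_w)$ is an open subgroup of $D_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:geometric}, we have $\alpha(N_A)=N_B$. Put $d=\trdeg K\ge1$.

\smallskip\noindent
\emph{Choice of $v$.}
Let $j\in J$ be transcendental. The Kummer characters of the units $1+nj$, $n\ge1$, are linearly independent on $N_B$, as their divisors show. We pull them back along $G_{K\Qb}\twoheadrightarrow N_A\cong N_B$. The fundamental group of a smooth projective model of $K\Qb$ is finitely generated. So, by purity, one of these characters is non-trivial on the inertia group $I_v\subset N_A$ of an extension $v$ of a divisorial valuation of $K$.

As $I_v\ne1$, the valuation ring of $v$ does not contain $A$. So $v$ is remote. By Lemma~\ref{lem:residue}, its residue field is algebraically closed, and $D_v/I_v=G_{K(v)}$, where $K(v)$ is the residue field of $v|_K$.

The group $I_v$ is procyclic. Let $Z\cong\Z_\ell$ be the image under $\alpha$ of its $\ell$-Sylow subgroup. It is normalized by $\alpha(D_v)$. Since $D_vN_A$ is open in $\Pi_A$, the group $\alpha(D_v)$ has open image in $G$. We are therefore in the situation of section~\ref{sec:weights}, and $\sigma$ is non-trivial on $1+J'$. We choose $\gamma$ as in \eqref{P}.

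\smallskip\noindent
\emph{Construction of $w$.}
An element of the normalizer of $Z$ acts on $B'$ and multiplies $\sigma$ by a unit of $\Z_\ell$. If it fixes $\gamma$, this unit is $1$. Hence an open subgroup of $\alpha(D_v)$ preserves the valuation of $B'$ given by Proposition~\ref{prop:valuation}. Let $(\fp,w)$ now denote an extension of that valuation to $\tilde B$. Since $\gamma$ has all $\ell$-power roots in $\tilde B$, assertion (b) of the same proposition shows that $Z\cap I_w$ is non-trivial, hence open in $Z$. The group $Z$ permutes the extensions transitively, so there are finitely many of them. It follows that $D_w$ contains an open subgroup of $\alpha(D_v)$.

\smallskip\noindent
\emph{The valuation $w$ is divisorial.}
Let $L_0$ be the residue field of $B$ at $\fp\cap B$, and let $E$ be the residue field of $w|_{L_0}$. The stabilizer of $\fp$ in $\Pi_B$ is $\Gal(k(\fp)/L_0)$. Thus $I_w$ is the inertia group of a valuation in a Galois extension of fields, and it is prosolvable. By Lemma~\ref{lem:residue}, the residue field of $w$ is algebraically closed, and $D_w/I_w=G_E$.

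A compatible system of roots of a uniformizer splits the surjection $D_v\to G_{K(v)}$. So $D_w$ contains a copy of an open subgroup of $G_{K(v)}$. By (G1), this copy embeds into $G_E$. By (G2), we obtain $\cd_pE\ge d+1\ge2$ for all $p$, so $E$ has characteristic zero and $\trdeg E\ge d-1$. The valuation $w|_{L_0}$ is non-trivial, and it is trivial on $\Q$. Hence
\[
\trdeg L_0\ge\trdeg E+1\ge d\ge\trdeg L .
\]
This forces $\fp\cap B=0$ and equality throughout. Thus $\fp=0$, and $w|_L$ is divisorial. This proves (a).

\smallskip\noindent
\emph{The reverse inclusion.}
It remains to show that $\alpha^{-1}(D_w)\subset D_v$. The group $I_w$ is now procyclic, so $Z\cap I_w$ is normal in $D_w$. Hence every $g\in\alpha^{-1}(D_w)$ normalizes $Z_1=\alpha^{-1}(Z\cap I_w)$, which is an open subgroup of the $\ell$-Sylow subgroup of $I_v$. Thus $Z_1\subset I_v\cap I_{v'}$ for $v'=gv$.

Suppose that $v'\ne v$. Both valuations have rank one, so there is $x=a/b$ with $a,b\in\tilde A$ and $v(x)<0<v'(x)$. Let $j_0$ be an element of the Jacobson radical of $A$ with $v(j_0)=v'(j_0)<0$. By \eqref{eq:approx}, for large $n$ the unit
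\[
u=1+\frac{aj_0^n}{1+bj_0^n}\in\tilde A^\times
\]
satisfies $v(u)<0=v'(u)$. Consider the open subgroup of $Z_1$ which fixes $u$. Being contained in $I_{v'}$, it fixes all $\ell$-power roots of $u$. Being open in the $\ell$-Sylow subgroup of $I_v$, it does not. This contradiction shows that $g\in D_v$.
\end{proof}

\section{The absolute theorem}\label{sec:absolute}

We can now recover the projection to $G$ and conclude.

\begin{theorem}\label{main-precise}
Let $A$ and $B$ be arithmetic Zariski rings over $\Z[1/\ell]$ with fields of fractions $K$ and $L$, and let $\alpha:\Pi_A\to\Pi_B$ be an isomorphism. Then there is a unique field isomorphism $\theta:\tilde L\to\tilde K$ with $\theta\circ\alpha(g)=g\circ\theta$ for all $g\in\Pi_A$. It satisfies $\theta(B)=A$.
\end{theorem}

\begin{proof}
By symmetry we may assume that $\trdeg K\ge\trdeg L$. Let $v$ and $w$ be as in Proposition~\ref{prop:decomposition}, and put $D=\alpha^{-1}(D_w)$. By (G1), the groups $D\cap I_v$ and $I_w$ are the largest closed normal prosolvable subgroups of $D$ and $D_w$. So $\alpha$ induces an isomorphism
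\[
D/(D\cap I_v)\xrightarrow{\ \sim\ }D_w/I_w
\]
between absolute Galois groups of finitely generated extensions of $\Q$. By Theorem~\ref{NUP}, it comes from an isomorphism between the residue fields of $w$ and $v$. The field $M$ embeds equivariantly into both residue fields, and this isomorphism restricts to an element $\tau\in G$ with
\[
\pr(\alpha(g))=\tau^{-1}\pr(g)\,\tau\qquad\text{for all } g\in D.
\]
Both sides are homomorphisms on $\Pi_A$, and by Proposition~\ref{prop:geometric} they are trivial on $N_A$. So they agree on the open subgroup $DN_A$. After changing the embedding $\Qb\subset\bar K$, we may assume that $\pr\circ\,\alpha=\pr$ on an open normal subgroup $V\subset\Pi_A$.

Let $A_1$ and $B_1$ be the finite \'etale extensions corresponding to $V$ and $\alpha(V)$. Theorem~\ref{hom-precise} applies to $\alpha|_V$ and to its inverse. It yields $V$-equivariant embeddings $\theta:\tilde L\to\tilde K$ and $\theta':\tilde K\to\tilde L$ with $\theta(B_1)\subset A_1$ and $\theta'(A_1)\subset B_1$. By the uniqueness assertion for the identity homomorphisms, they are mutually inverse.

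For $g\in\Pi_A$, the embedding $g^{-1}\circ\theta\circ\alpha(g)$ is again $V$-equivariant, so it equals $\theta$. Hence $\theta$ is equivariant for all of $\Pi_A$, and it is the only such embedding. Taking invariants in $\theta(B_1)=A_1$ gives $\theta(B)=A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollaries~\ref{cor:local} and \ref{cor:germ}]
The map in Theorem~\ref{main} is surjective by Theorem~\ref{main-precise} and injective by Theorem~\ref{hom}.

In both corollaries the function fields are transcendental, because the schemes have dimension at least two. The local ring at a non-generic point has a non-zero maximal ideal, and the Jacobson radical of $(1+I)^{-1}\cO(X)$ contains $I\ne0$. So the rings in question are arithmetic Zariski rings, where in Corollary~\ref{cor:local} we take $\ell$ different from the residue characteristics of $x$ and $y$. Finally, an isomorphism between local rings of schemes of finite type over $\Z$ extends to open neighbourhoods, uniquely up to shrinking.
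\end{proof}

\end{document}
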